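\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ab}{\mathbb{A}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Nb}{\mathbb{N}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\Lbar}{\overline{L}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\id}{id}

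\title{Polynomial parametrizations after Morin}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We use linear spaces at infinity to solve equations in many variables by polynomial formulas. In 1940, Morin showed that a general projective hypersurface of degree $d$ and large dimension is unirational. His parametrizations have denominators, which cannot be cleared on an affine hypersurface such as $F=1$. We give a construction with no denominators. It shows that the complement of every smooth complex hypersurface of degree $d$ in $\Pb^n$ is dominated by affine space once $n\ge 2^{d^22^{d-1}}$, and is an image of affine space for all large $n$. More generally, over any field of characteristic $0$ to which Brauer's theorem on forms applies, a single polynomial formula gives every nonsingular solution of a system $f(x)=c$ of large rank, for all $c$ at once. This extends theorems of Morin, Predonzan, Harris--Mazur--Pandharipande, Brauer and Bik--Draisma--Snowden.
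\end{abstract}

\section{Introduction}
Our aim is to show that the solutions of an equation in sufficiently many variables can be written down using polynomials alone. Take a nonsingular complex form $F$ of degree $d$, and consider the equation
\[
    F(x_0,\ldots,x_n)=1.
\]
We ask for polynomials $x_i=\Phi_i(s_1,\ldots,s_M)$ which satisfy it identically and which produce the general solution, or better, every solution. The same polynomials then parametrize the complement of the hypersurface $X=\{F=0\}\subset\Pb^n$. A necessary condition is that $n\ge d$, since otherwise this complement carries a nonzero logarithmic $n$-form.

If rational functions are allowed, the answer for large $n$ is classical. Morin \cite{Mo} proved that a general hypersurface of degree $d$ and large dimension is unirational. Predonzan \cite{Pr} did the same for complete intersections, and Harris, Mazur and Pandharipande \cite{HMP} for all smooth hypersurfaces. Complete unirational varieties and unirational affine cones are in fact images of affine space \cite{AKZ,Ar2}. None of this bears on the question above: the variety $\Pb^n\setminus X$ is rational for every $d$, and the whole difficulty is to avoid poles. For complements of arbitrary degree, the results we know of concern polynomial \emph{curves} \cite{HT,CZ1,CZ2}. We answer the question for every degree.

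\begin{theorem}\label{t:intro}
    Let $X=\{F=0\}\subset\Pb^n_\C$ be a smooth hypersurface of degree $d\ge3$. Let $U$ be either $\Pb^n\setminus X$ or the affine hypersurface $\{F=1\}\subset\Ab^{n+1}$.
    \begin{enumerate}
        \item If $n\ge 2^{d^22^{d-1}}$, there is a dominant morphism $\Ab^M\to U$ for some $M$.
        \item If $n$ is sufficiently large in terms of $d$, there is a surjective morphism $\Ab^M\to U$ for some $M$.
    \end{enumerate}
\end{theorem}

The second statement is a special case of an arithmetic one, for which we need two definitions. A \emph{system of type} $(d_1,\ldots,d_r)$, where all $d_i\ge1$, is a tuple of polynomials $f=(f_1,\ldots,f_r)$ with $\deg f_i\le d_i$. Its \emph{leading forms} are the components $F_i$ of $f_i$ of degree $d_i$. Following Birch \cite{Bi}, the \emph{rank} $\rk G$ of a form $G$ is the codimension of its critical locus $\Crit(G)=\{\nabla G=0\}$. The rank of $f$ is the least rank of a nontrivial linear combination, over an algebraic closure, of leading forms of the same degree. Thus a nonsingular form of degree at least $2$ in $n$ variables has rank $n$.

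Next, given a function $\phi\colon\Nb\to\Nb$, call a field \emph{$\phi$-Brauer} if, for each $e$, every diagonal form of degree $e$ in more than $\phi(e)$ variables has a nontrivial zero over it. For suitable $\phi$, examples are algebraically or solvably closed fields, $C_i$ fields, $p$-adic fields and totally imaginary number fields (see \cite[\S2]{BDS}).

\begin{theorem}\label{t:main}
    For all $d$, $r$ and $\phi$, there is an $N$ with the following property. Let $K$ be a $\phi$-Brauer field of characteristic $0$, and let $f\colon\Ab^n\to\Ab^r$ be a system over $K$ with all $d_i\le d$ and $\rk f\ge N$. Then there is a polynomial map $\Phi\colon\Ab^r\times\Ab^M\to\Ab^n$, defined over $K$, such that:
    \begin{enumerate}
        \item $f(\Phi(c,s))=c$ identically;
        \item for every $\phi$-Brauer field $L\supset K$ and every $c\in L^r$,
        \[
            \Phi(c,L^M)=\{x\in L^n~|~f(x)=c\text{ and }df_x\text{ is surjective}\}.
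        \]
    \end{enumerate}
\end{theorem}

\begin{corollary}\label{c:main}
    In the situation of Theorem~\ref{t:main}, let $c\in K^r$, and let $Z\subset f^{-1}(c)$ be the locus where $df$ is surjective.
    \begin{enumerate}
        \item Every finite subset of $Z(K)$ lies in $\gamma(K)$ for some $K$-morphism $\gamma\colon\Ab^1\to Z$.
        \item For every finite set of inequivalent nontrivial absolute values $v$ on $K$, the set $Z(K)$ is dense in $\prod_v Z(K_v)$.
    \end{enumerate}
\end{corollary}

\noindent
The first part of Theorem~\ref{t:intro} is contained in Theorem~\ref{t:dom} below. The remaining statements are proved in Section~\ref{s:all}.

\begin{remark}\mbox{}
    \begin{enumerate}
        \item Over a $\phi$-Brauer field, Brauer \cite{Br} proved that forms in many variables have a nontrivial common zero. The closest predecessor of Theorem~\ref{t:main} is due to Bik, Draisma and Snowden \cite{BDS}, who showed that the zeros are Zariski dense when the rank is large. Their result also covers infinite fields of positive characteristic. Over number fields, weak approximation for forms in many variables is due to Skinner \cite{Sk}, and Zhang \cite{Zh} has recently joined rational points on complete intersections of large dimension by rational curves.
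        \item The hypothesis on $K$ is necessary. If $K$ is not $\phi$-Brauer for any $\phi$, then in some degree there are diagonal forms of arbitrarily large rank with no nontrivial zero, and for these $\Phi$ cannot exist.
        \item Some hypothesis on $L$ is necessary as well. Otherwise, taking $L$ to be the function field of the cone $F=0$ would show that $X$ is retract rational. By Hotchkiss \cite{Ho}, this fails for very general $X$ of degree at least $5$, in every dimension. For the same reason, no choice of $\Phi(0,-)$ is generically injective for such $F$.
        \item Evaluating the map of Theorem~\ref{t:intro} on $\Z^M$ shows that the solutions of $F=1$ in a suitable finitely generated subring of $\C$ are Zariski dense. This applies to forms with transcendental coefficients.
    \end{enumerate}
\end{remark}

Theorem~\ref{t:intro} touches on two broader questions. The first is Arzhantsev's problem \cite[Problem 1]{Ar1} of determining which varieties are images of affine space. The examples in \cite{Ar1} come from large automorphism groups or from charts isomorphic to affine space, and we use neither. The second, due to Forstneri\v{c} and L\'arusson, asks whether $\Pb^n\setminus X$ is an Oka manifold for general $X$ and $n\gg d$; see Xie \cite{Xi}, who treats cubics. A positive answer requires a dominant holomorphic map from $\C^n$. Theorem~\ref{t:intro} supplies a polynomial one, though we do not prove the Oka property here. Our bound is doubly exponential in $d$, and so the following remains open.

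\begin{problem}
    Find the least $n$ such that the complement of a general hypersurface of degree $d$ in $\Pb^n$ is dominated by affine space.
\end{problem}

\paragraph*{Remarks on the Proof.}
As in the work of Morin and Predonzan, we begin with a linear space $y(t)=t_1y_1+\cdots+t_my_m$ on which the leading form of $f$ vanishes. For any point $w$, the polynomial
\[
    P(t)=f(w+y(t))
\]
then has degree at most $d-1$, and its top part is an affine-linear function of $w$. The classical argument treats $P=0$ as a new hypersurface over a function field. Denominators appear as soon as one solves linear equations over that field.

We instead use the freedom in $w$ to make the top part of $P$ equal to one fixed form. The main point is that this form can be chosen so that, \emph{whatever the lower order terms may be}, $P$ has a zero which is a polynomial in its coefficients (Proposition~\ref{p:zero}). The zero is found by a sequence of substitutions, each modeled on the translation which removes the second term of a polynomial in one variable. This gives a polynomial family of solutions. Letting $y$ move inside a larger linear space makes the family dominant.

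Two more steps are needed to reach every solution. First, the linear spaces we use are themselves the solutions of a system of large rank, so the dominance theorem lets us move them polynomially. This reaches every point at which the Taylor components of $f$ have large rank. Second, we substitute sums of powers for the variables. After this substitution, every nonsingular solution lifts to a point of that kind.

\paragraph*{Outline of the Paper.}
Section~\ref{s:linear} produces the linear spaces. Section~\ref{s:formula} constructs the polynomial formula for a zero. Section~\ref{s:dom} proves dominance, and Section~\ref{s:all} proves Theorem~\ref{t:main} and its consequences. Appendix~\ref{a:bounds} computes the bound in Theorem~\ref{t:intro}, and Appendix~\ref{a:hist} describes the sources of the method.

\paragraph*{Conventions.}
All fields have characteristic $0$. Dimensions and ranks are computed over an algebraic closure. The empty set has infinite codimension, so a nonzero linear form has infinite rank. A \emph{cone} is a closed subset of a vector space which is stable under scaling. We write $V=\Ab^n$ for the source of $f$ and, from now on, $d=\max d_i$. Linear systems present no difficulty, so we assume $d\ge2$. There are finitely many types with given $d$ and $r$, so our constants may depend on the type.

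\section{Linear Spaces at Infinity}\label{s:linear}
We need linear spaces on which the leading forms vanish, and along which their first derivatives are as independent as possible. The results of this section are standard in substance (cf. \cite{Bi,Sc,KZ}). We include short proofs, which also give explicit constants.

\subsection*{Ranks and Frames}
\begin{notation}
    An \emph{$m$-frame} is a tuple $y=(y_1,\ldots,y_m)\in V^m$; we do not require the $y_a$ to be independent. Put $y(t)=\sum_a t_ay_a$. Given forms $F=(F_1,\ldots,F_r)$ on $V$, let $F^{[m]}$ be the system of forms on $V^m$ consisting of the coefficients of the polynomials $F_i(y(t))$ in $t$. The coefficients of $F_i(y(t))$ have degree $d_i$ in $y$.
\end{notation}

\begin{lemma}\label{l:rank}\mbox{}
    \begin{enumerate}
        \item If $G$ is a form and $\lambda$ is a linear map, then $\rk(G\circ\lambda)\le\rk G$.
        \item Among systems of a given type on $V$, those of rank at least $\rho$ form a Zariski open set.
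        \item Every subsystem of $F^{[m]}$ has rank at least $\rk F$.
    \end{enumerate}
\end{lemma}
\begin{proof}
    The first two statements are clear in degree $1$. In higher degrees, critical loci are nonempty cones. Taking the preimage of such a cone under a linear map cannot increase its codimension, and $\Crit(G\circ\lambda)\supset\lambda^{-1}(\Crit G)$. This gives (1). The dimension of $\Crit(G)$ is upper semicontinuous in $G$, and the linear combinations in the definition of rank range over projective spaces. This gives (2).

    For (3), a nontrivial combination of the forms of degree $e$ in $F^{[m]}$ can be written
    \[
        G(y)=\sum_{d_i=e}\beta_i\big(F_i(y(t))\big),
    \]
    where the $\beta_i$ are linear functionals on forms of degree $e$ in $t$, not all zero. Powers of linear forms span the forms of degree $e$. Hence there is a $u$ for which the numbers $c_i=\beta_i((u\cdot t)^e)$ are not all zero. The pullback of $G$ along $v\mapsto(u_1v,\ldots,u_mv)$ is $\sum c_iF_i$, so (1) gives $\rk G\ge\rk F$.
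\end{proof}

\begin{definition}
    Let $W_m$ be the space of $r$-tuples of forms in $t_1,\ldots,t_m$ of degrees $d_1-1,\ldots,d_r-1$. The \emph{polar map} of an $m$-frame $y$ is the linear map
    \[
        \pi_y\colon V\to W_m,\qquad w\mapsto\big((\partial_wF_i)(y(t))\big)_i.
    \]
    We call $y$ \emph{null} if $F_i(y(t))=0$ for all $i$, and \emph{free} if $\pi_y$ is surjective. An \emph{equipped frame} is a pair $(y,\sigma)$, where $y$ is null and $\sigma\colon W_m\to V$ is a linear map with $\pi_y\sigma=\id$. We denote the variety of equipped $m$-frames by $\Ec_m$.
\end{definition}

\begin{remark}\label{r:E}
    Let $a=\dim W_m$. Identify $\sigma$ with the $a$-frame $(\sigma_\alpha)$ of its values on the monomial basis of $W_m$. The matrix entries of $\pi_y\sigma$ are then the coefficients of the monomials $s_\alpha t^\nu$, with $|\nu|=d_i-1$, in
    \[
        F_i\Big(y(t)+\sum_\alpha s_\alpha\sigma_\alpha\Big).
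    \]
    Therefore $\Ec_m$ is a fiber of a subsystem of $F^{[m+a]}$.
\end{remark}

\subsection*{Existence of Equipped Frames}
\begin{lemma}\label{l:free}
    The $m$-frames which are not free form a cone in $V^m$ of codimension at least $\rk F-\dim W_m$.
\end{lemma}
\begin{proof}
    The locus is closed. It is stable under scaling, because scaling $y$ rescales each of the $r$ components of $\pi_y$. We may assume that $\rk F>0$ and that the field is algebraically closed. For a nonzero functional $\beta=(\beta_i)$ on $W_m$, put
    \[
        Z_\beta=\{y\in V^m~|~\beta\circ\pi_y=0\}.
    \]
    The locus in question is the union of the $Z_\beta$, so it is enough to show that each $Z_\beta$ has codimension at least $\rk F$.

    Let $e$ be the largest $d_i$ with $\beta_i\ne0$. If $e=1$, then $\beta\circ\pi_y$ is a nontrivial combination of the linear forms among the $F_i$, and $Z_\beta$ is empty. Suppose $e\ge2$, and let $\beta'$ be obtained from $\beta$ by discarding the $\beta_i$ with $d_i<e$. The equations of $Z_\beta$ have degree at most $e-1$ in $y$, and their parts of degree $e-1$ define the cone $Z_{\beta'}$. Comparing points at infinity gives $\dim Z_\beta\le\dim Z_{\beta'}$. Choose $u$ so that the numbers $c_i=\beta_i((u\cdot t)^{e-1})$, for $d_i=e$, are not all zero. The preimage of $Z_{\beta'}$ under $v\mapsto(u_1v,\ldots,u_mv)$ is $\Crit(\sum c_iF_i)$. Hence $Z_{\beta'}$ has codimension at least $\rk F$.
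\end{proof}

\begin{lemma}\label{l:irr}
    If $f$ is a system of $r$ polynomials with $\rk f\ge2r+2$, then every fiber of $f$ is nonempty and geometrically integral.
\end{lemma}
\begin{proof}
    Work over an algebraically closed field $K$. A $1$-frame $v$ is free exactly when the $dF_i$ are independent at $v$. By Lemma~\ref{l:free}, this holds outside a set of codimension at least $r+2$. Every component of the scheme $\{F=0\}$ has codimension at most $r$. It follows that this scheme is a complete intersection which is smooth in codimension $1$, and so it is normal. Being a cone, it is connected. Thus $F_1,\ldots,F_r$ is a regular sequence and $K[x]/(F)$ is a domain. Because the sequence is regular, this domain is the associated graded ring of $K[x]/(f-c)$ for the filtration by degree. Hence $K[x]/(f-c)$ is a domain for every $c$.
\end{proof}

Our one arithmetic input is the following theorem \cite{Br}; see \cite{Wo} for explicit constants.

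\begin{theorem}[Brauer]\label{t:brauer}
    For all $d$, $b$ and $\phi$, there is an $\Omega$ such that, over any $\phi$-Brauer field, any $b$ forms of positive degrees at most $d$ in $\Omega$ variables have a nontrivial common zero.
\end{theorem}

\begin{corollary}\label{c:frames}
    Let $K$ be $\phi$-Brauer. If $\rk f$ is sufficiently large in terms of $d$, $r$, $m$ and $\phi$, then $\Ec_m(K)\ne\emptyset$.
\end{corollary}
\begin{proof}
    It suffices to find a free null frame over $K$. If every frame is free, take $y=0$. Otherwise, let $\Omega$ be the constant of Theorem~\ref{t:brauer} for the system $F^{[m]}$. By Lemma~\ref{l:free}, we may assume that the cone of non-free frames has codimension at least $\Omega$. Since $K$ is infinite, there is a subspace of $V^m$ of dimension $\Omega$, defined over $K$, which meets this cone only at $0$. By Theorem~\ref{t:brauer}, the subspace contains a nonzero null frame over $K$, and this frame is free.
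\end{proof}

\section{Polynomial Formulas for a Zero}\label{s:formula}
We now construct polynomials which have a zero given by a polynomial formula, no matter how their lower order terms are changed. The first nontrivial case already shows the mechanism.

\begin{example}
    Let $P=t_1t_2+at_1+bt_2+c$. The choice $t_2=1-a$ makes the coefficient of $t_1$ equal to $1$. We can then solve for $t_1$ without dividing, and we find the zero
    \[
        (t_1,t_2)=(ab-b-c,\;1-a).
    \]
    When $P=t_1t_2+t_1$, this zero is the origin.
\end{example}

\begin{proposition}\label{p:zero}
    For every type $(d_1,\ldots,d_r)$, there are an integer $m$ and polynomials $T_1,\ldots,T_r\in\Z[t_1,\ldots,t_m]$, with $\deg T_i\le d_i-1$ and $T(0)=0$, for which the following holds. Let $\Pc$ be the affine space of tuples $P$ with $\deg(P_i-T_i)\le d_i-2$ for all $i$. Then there is a polynomial map $\tau\colon\Pc\to\Ab^m$, with integer coefficients, such that
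    \[
        P(\tau(P))=0\quad\text{for all }P\in\Pc,\qquad\text{and}\qquad\tau(T)=0.
    \]
\end{proposition}
\begin{proof}
    We define sets of variables $Y_j$, sets $M_j$ of monomials of degree $j$, and polynomials $T_{i,j}$ by recursion. Start with $M_0=\{1\}$ and $T_{i,0}=0$. For $0\le j\le d-2$, introduce new variables
    \[
        Y_{j+1}=\{t_{i,\mu}~|~\mu\in M_j,\ d_i\ge j+2\},
    \]
    and put
    \begin{align*}
        M_{j+1}&=\{\mu t~|~\mu\in M_j,\ t\in Y_1\cup\cdots\cup Y_{j+1}\},\\
        T_{i,j+1}&=T_{i,j}+\sum_{\mu\in M_j}t_{i,\mu}\,\mu,
    \end{align*}
    where the sum is omitted if $d_i<j+2$. Let $t_1,\ldots,t_m$ be the variables in $Y_1\cup\cdots\cup Y_{d-1}$, and let $T_i=T_{i,d-1}$.

    Let $\Pc_j$ be the space of tuples $P$ in the variables $Y_1\cup\cdots\cup Y_j$ such that each $P_i-T_{i,j}$ has degree at most $d_i-2$ and contains no monomial divisible by a member of $M_j$. The members of $M_{d-1}$ have degree $d-1$, so $\Pc_{d-1}=\Pc$. Also $\Pc_0=\{0\}$.

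    Let $P\in\Pc_{j+1}$. A monomial in $Y_1\cup\cdots\cup Y_{j+1}$ which is a proper multiple of a member of $M_j$ is divisible by a member of $M_{j+1}$. We can therefore write
    \[
        P_i=T_{i,j+1}+\sum_{\mu\in M_j}e_{i,\mu}\,\mu+R_i,
    \]
    where $\deg R_i\le d_i-2$ and no monomial of $R_i$ is divisible by a member of $M_j$. For degree reasons, the constant $e_{i,\mu}$ vanishes unless $d_i\ge j+2$. Now substitute
    \[
        t_{i,\mu}=-e_{i,\mu}\qquad\text{for all }t_{i,\mu}\in Y_{j+1}.
    \]
    This turns $P_i$ into $T_{i,j}+R_i'$, where every monomial of $R_i'$ divides a monomial of $R_i$. So the new tuple lies in $\Pc_j$.

    Starting from $P\in\Pc$, perform these substitutions for $j=d-2,\ldots,0$ in turn. Each variable receives a value which is an integer polynomial in the coefficients of $P$, and these values define $\tau(P)$. The final tuple is $P(\tau(P))\in\Pc_0$, which is zero. If $P=T$, then every $e_{i,\mu}$ vanishes at every stage, so $\tau(T)=0$.
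\end{proof}

From now on, $m$, $T$ and $\tau$ are those attached to the type of $f$.

\begin{proposition}\label{p:theta}
    Let $f$ be a system over a field $K$. There is a $K$-morphism
    \[
        \Theta\colon\Ab^r\times\Ec_m\times V\to V
    \]
    such that:
    \begin{enumerate}
        \item $f(\Theta(c,y,\sigma,w))=c$;
        \item if $f(w+y(t))=c+T(t)$, then $\Theta(c,y,\sigma,w)=w$.
    \end{enumerate}
\end{proposition}
\begin{proof}
    Put $P_w(t)=f(w+y(t))-c$. Since $y$ is null, the $i^{th}$ entry of $P_w$ has degree at most $d_i-1$. For any such tuple $P$, let $P^{\rm top}\in W_m$ consist of the components of degrees $d_i-1$. Expanding in $t$ gives
    \[
        P_w^{\rm top}=\pi_y(w)+P_0^{\rm top}.
    \]
    Set
    \[
        w'=w+\sigma(T^{\rm top}-P_w^{\rm top}).
    \]
    Then $P_{w'}^{\rm top}=T^{\rm top}$, that is, $P_{w'}\in\Pc$. Define
    \[
        \Theta(c,y,\sigma,w)=w'+y(\tau(P_{w'})).
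    \]
    This is polynomial in all of its arguments, and (1) is the identity $P_{w'}(\tau(P_{w'}))=0$. If $P_w=T$, then $w'=w$ and $\tau(P_{w'})=0$, which gives (2).
\end{proof}

Together with Corollary~\ref{c:frames}, this has the following consequence.

\begin{corollary}\label{c:solve}
    Let $K$ be $\phi$-Brauer. If $\rk f$ is sufficiently large in terms of $d$, $r$ and $\phi$, then $f\colon K^n\to K^r$ is surjective.\qed
\end{corollary}

\section{Dominant Families of Solutions}\label{s:dom}
\begin{theorem}\label{t:dom}
    Let $f$ be a system over $K$, and let $c\in K^r$. There is a dominant $K$-morphism from an affine space to $f^{-1}(c)$ in each of the following cases:
    \begin{enumerate}
        \item $K$ is $\phi$-Brauer, and $\rk f$ is sufficiently large in terms of $d$, $r$ and $\phi$;
        \item $K$ is algebraically closed, $r=1$, $d\ge3$ and $\rk f\ge2^{d^22^{d-1}}$.
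    \end{enumerate}
\end{theorem}

Before giving the proof, we set up a family of frames which will also be used in the next section.

\subsection*{Moving the Frame}
Fix an integer $\rho\ge1$, and put
\[
    \ell=r\rho,\qquad k=m+\ell,\qquad a=\dim W_k.
\]
Write a point of $\Ec_k$ as $\epsilon=(y,z,\sigma)$, with $y\in V^m$ and $z\in V^\ell$, and use coordinates $t$ for $y$ and $u$ for $z$. For an $\ell\times m$ matrix $A$, define an $m$-frame $y_A$ by
\[
    y_A(t)=y(t)+z(At).
\]
This frame is null, and $\pi_{y_A}(w)$ is obtained from $\pi_{(y,z)}(w)$ by substituting $u=At$. The substitution fixes the subspace $W_m\subset W_k$ of tuples which do not involve $u$. Hence $(y_A,\sigma|_{W_m})\in\Ec_m$, and we obtain a morphism
\begin{equation}\label{e:psi}
    \Psi(c,\epsilon,A,w)=\Theta(c,y_A,\sigma|_{W_m},w),\qquad\text{with}\quad f(\Psi(c,\epsilon,A,w))=c.
\end{equation}

\begin{definition}
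    For $x\in V$, let $f_{i,x}^{(j)}$ be the component of degree $j$ of the polynomial $v\mapsto f_i(x+v)$. The \emph{Taylor system} of $f$ at $x$ is the system of forms
    \[
        D_xf=\big(f_{i,x}^{(j)}~|~1\le i\le r,\ 1\le j\le d_i\big).
    \]
    It contains the leading forms $F_i=f_{i,x}^{(d_i)}$. We say that $\epsilon=(y,z,\sigma)\in\Ec_k$ is \emph{adapted} to $x$ if the system of forms in $u$
    \begin{equation}\label{e:adapted}
        \big(f_{i,x}^{(j)}(z(u))~|~1\le i\le r,\ 1\le j\le d_i-1\big)
    \end{equation}
    has rank at least $\rho$. By Lemma~\ref{l:rank}(2), this is an open condition on $(x,\epsilon)$.
\end{definition}

Let
\[
    r_1=\sum_i\left(\binom{m+d_i-1}{d_i-1}-1\right).
\]
Call $\rho$ \emph{sufficient} for a field $L$ if every system over $L$ of $r_1$ polynomials, with degrees less than $d$ and rank at least $\rho$, is surjective on $L$-points. Note that $r_1$ does not depend on $\rho$. By Lemma~\ref{l:irr}, $\rho=2r_1+2$ is sufficient for all algebraically closed fields. By Corollary~\ref{c:solve}, some $\rho$ is sufficient for all $\phi$-Brauer fields.

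\begin{lemma}\label{l:hit}
    Suppose that $\rho$ is sufficient for $L\supset K$, and that $\epsilon\in\Ec_k(L)$ is adapted to $x\in L^n$. Then there is a matrix $A$ over $L$ with $\Psi(f(x),\epsilon,A,x)=x$.
\end{lemma}
\begin{proof}
    By Proposition~\ref{p:theta}(2), it suffices to solve
    \[
        f(x+y(t)+z(At))=f(x)+T(t).
    \]
    In the $i^{th}$ entry, the two sides already agree in degree $0$, and both vanish in degree $d_i$. What remains is to prescribe the $r_1$ coefficients of the forms
    \[
        f_{i,x}^{(j)}(y(t)+z(At)),\qquad 1\le j\le d_i-1.
    \]
    Such a coefficient is a polynomial of degree at most $j$ in $A$. Its part of degree $j$ is the corresponding coefficient of $f_{i,x}^{(j)}(z(At))$. Regard the columns of $A$ as an $m$-frame in $\Ab^\ell$. The leading forms of our equations are then $G^{[m]}$, where $G$ is the system \eqref{e:adapted}. By Lemma~\ref{l:rank}(3), they have rank at least $\rho$, so the equations have a solution over $L$.
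\end{proof}

\subsection*{Existence of Adapted Frames}
Index the $\ell$ coordinates $u$ as $u_{i,b}$, with $1\le i\le r$ and $1\le b\le\rho$, and put
\[
    H_i(u)=\sum_{j=1}^{d_i-1}\sum_{b=1}^{\rho}u_{i,b}^j.
\]
Consider the equations
\begin{equation}\label{e:model}
    f(x+y(t)+z(u))=c+H(u),\qquad \pi_{(y,z)}\sigma=\id,
\end{equation}
where the first is an identity in $(t,u)$. Comparing coefficients, these amount to
\[
    r_2=\sum_i\binom{k+d_i}{d_i}+a^2
\]
scalar equations.

\begin{lemma}\label{l:model}\mbox{}
    \begin{enumerate}
        \item If \eqref{e:model} holds, then $f(x)=c$, and $(y,z,\sigma)$ is a point of $\Ec_k$ adapted to $x$.
        \item As a system in the unknowns $(x,y,z,\sigma)$, \eqref{e:model} has degrees at most $d$ and rank at least $\rk f$.
        \item Fix $x$, put $c=f(x)$, and omit the constant terms in $(t,u)$. As a system in the unknowns $(y,z,\sigma)$, \eqref{e:model} then has rank at least $\rk D_xf$.
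    \end{enumerate}
\end{lemma}
\begin{proof}
    For (1), the terms of degree $0$ give $f(x)=c$, and those of degree $d_i$ show that $(y,z)$ is null. The system \eqref{e:adapted} consists of the forms $\sum_bu_{i,b}^j$. A nontrivial combination of these in one degree is a diagonal form with at least $\rho$ nonzero coefficients, so it has rank at least $\rho$.

    For (2), the coefficient of a monomial $(t,u)^\nu$ in $f_i(x+y(t)+z(u))$ has degree at most $d_i$ in $(x,y,z)$. Its part of degree $d_i$ is the coefficient of $t_0^{d_i-|\nu|}(t,u)^\nu$ in $F_i(t_0x+y(t)+z(u))$. Combined with Remark~\ref{r:E}, this shows that the leading forms of \eqref{e:model} are distinct members of $F^{[1+k+a]}$. In (3), the nonconstant parts of the equations are, in the same way, distinct members of $(D_xf)^{[k+a]}$. Both statements now follow from Lemma~\ref{l:rank}(3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:dom}]
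    Take $\rho=2r_1+2$. In both cases, \eqref{e:model} has a solution $(x,\epsilon)$ over $K$. In the first case, this follows from Lemma~\ref{l:model}(2) and Corollary~\ref{c:solve}. In the second, it follows from Lemmas~\ref{l:model}(2) and~\ref{l:irr}, because $2r_2+2\le2^{d^22^{d-1}}$ by Lemma~\ref{l:numbers}.

    The points of $f^{-1}(c)$ to which $\epsilon$ is adapted form an open set containing $x$. By Lemma~\ref{l:irr}, $f^{-1}(c)$ is geometrically irreducible, so this open set is dense. By Lemma~\ref{l:hit} with $L=\Kbar$, it lies in the image of the $K$-morphism
    \[
        \Ab^{\ell m}\times V\to f^{-1}(c),\qquad(A,w)\mapsto\Psi(c,\epsilon,A,w).\qedhere
    \]
\end{proof}

\section{A Formula for All Nonsingular Solutions}\label{s:all}
We deduce Theorem~\ref{t:main} from two propositions. The first reaches all points at which the Taylor system has large rank.

\begin{proposition}\label{p:good}
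    For all $d$, $r$ and $\phi$, there is an $N_0=N_0(d,r,\phi)$ with the following property. Let $f$ be a system of $r$ polynomials of degrees at most $d$ over a $\phi$-Brauer field $K$, with $\rk f\ge N_0$. Then there is a polynomial map $\Phi\colon\Ab^r\times\Ab^M\to V$ over $K$, with $f(\Phi(c,s))=c$, such that
    \[
        x\in\Phi(f(x),L^M)
    \]
    whenever $L\supset K$ is $\phi$-Brauer and $x\in L^n$ satisfies $\rk D_xf\ge N_0$.
\end{proposition}

The condition on $x$ can fail at a nonsingular solution. For example, take $f=\sum x_a^d$ with $d\ge 3$, and $x=(1,0,\ldots,0)$. The quadratic Taylor component then has rank $1$. The second proposition gets around this. Given $N_1\ge1$, introduce variables $\xi_a$ and $\eta_{a,j,b}$, for $1\le a\le n$, $1\le j\le d$ and $1\le b\le N_1$, and define a map $\psi$ to $V$ by
\[
    \psi(\xi,\eta)_a=\xi_a+\sum_{j=1}^d\sum_{b=1}^{N_1}\eta_{a,j,b}^{\,j}.
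\]
We regard $g=f\circ\psi$ as a system of type $(dd_1,\ldots,dd_r)$.

\begin{proposition}\label{p:subst}
    If $\rk f\ge2N_1$ and $df_x$ is surjective, then $\rk D_{(x,0)}g\ge N_1$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t:main}]
    Choose $N_1\ge\max\{N_0(d^2,r,\phi),r+1\}$, and let $N=2N_1$. By Lemma~\ref{l:irr}, $f$ is dominant, so $df_x$ is surjective for some $x$. A Taylor system of $g$ contains the leading forms of $g$, so Proposition~\ref{p:subst} gives $\rk g\ge N_1$. Let $\Phi'$ be the map which Proposition~\ref{p:good} attaches to $g$, and put $\Phi=\psi\circ\Phi'$. Then
    \[
        f(\Phi(c,s))=g(\Phi'(c,s))=c.
    \]
    Differentiating in $c$ shows that $df$ is surjective at every point of the image of $\Phi$.

    Conversely, let $L\supset K$ be $\phi$-Brauer, and let $x\in L^n$ with $f(x)=c$ and $df_x$ surjective. By Propositions~\ref{p:subst} and~\ref{p:good}, we have $(x,0)=\Phi'(c,s)$ for some $s\in L^M$. Hence $x=\psi(x,0)=\Phi(c,s)$.
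\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:intro}]
    The form $F$ has rank $n+1$, and $dF$ vanishes nowhere on $\{F=1\}$. The projection $\{F=1\}\to\Pb^n\setminus X$ is surjective. The two statements therefore follow from Theorem~\ref{t:dom}(2) and Theorem~\ref{t:main} respectively.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:main}]
    For (1), lift the given points to $K^M$, and pass a polynomial curve through the lifts by Lagrange interpolation. For (2), the $e^{th}$ powers form an open subgroup of $K_v^\times$. So every diagonal form over $K_v$ becomes a form over $K$ after rescaling the variables, and $K_v$ is $\phi$-Brauer. Thus $\Phi(c,-)$ induces a continuous surjection $\prod_vK_v^M\to\prod_vZ(K_v)$. By the approximation theorem for absolute values, $K^M$ is dense in the source.
\end{proof}

\subsection{Proof of Proposition~\ref{p:good}}
\begin{proof}
    Choose $\rho$ sufficient for all $\phi$-Brauer fields, and define $k$, $r_2$ and $\Psi$ as in Section~\ref{s:dom}. By Remark~\ref{r:E} and Lemma~\ref{l:rank}(3), $\Ec_k$ is a fiber of a system of rank at least $\rk f$, whose type is bounded in terms of $d$, $r$ and $\phi$. Choose $N_0\ge2r_2+2$ so large that Lemma~\ref{l:irr} and Theorem~\ref{t:dom}(1) apply to this system. Then $\Ec_k$ is geometrically irreducible, and there is a dominant $K$-morphism $\gamma\colon\Ab^{M'}\to\Ec_k$. Define
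    \[
        \Phi(c,s',A,w)=\Psi(c,\gamma(s'),A,w).
    \]
    By \eqref{e:psi}, $f\circ\Phi=c$.

    Now let $x\in L^n$ with $\rk D_xf\ge N_0$. By Lemmas~\ref{l:model}(3) and~\ref{l:irr}, the equations \eqref{e:model} have a solution over $\Lbar$ with this $x$. By Lemma~\ref{l:model}(1), the points of $\Ec_k$ adapted to $x$ therefore form a nonempty open set over $\Lbar$. This set is dense, so its preimage under $\gamma$ is open and nonempty. As $L$ is infinite, the preimage contains a point $s'\in L^{M'}$. Lemma~\ref{l:hit} now gives a matrix $A$ over $L$ with $\Phi(f(x),s',A,x)=x$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:subst}}
We work over an algebraically closed field, and begin with a lemma on powers.

\begin{lemma}\label{l:powers}
    Let $G(v_1,\ldots,v_s)$ be a form of degree at least $2$, and let $e_1,\ldots,e_s\ge1$ be such that $G'(u)=G(u_1^{e_1},\ldots,u_s^{e_s})$ is homogeneous. Then $\rk G'\ge\frac12\rk G$.
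\end{lemma}
\begin{proof}
    For $S\subset\{1,\ldots,s\}$, let $Z_S$ be the cone defined by $v_l=0$ for $l\in S$ and $\partial_lG(v)=0$ for $l\notin S$. Its codimension is at least $|S|$. Imposing $|S|$ further homogeneous equations of positive degree cuts it down to a subset of $\Crit(G)$, so its codimension is also at least $\rk G-|S|$. Hence $Z_S$ has codimension at least $\frac12\rk G$. By the chain rule, the finite map $u\mapsto(u_l^{e_l})_l$ sends $\Crit(G')$ into the union of the $Z_S$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:subst}]
    A nontrivial combination of the forms of degree $j$ in $D_{(x,0)}g$ is the component of degree $j$ of
    \[
        h(x+\psi(\xi,\eta)),\qquad\text{where } h=\sum_{dd_i\ge j}c_if_i
    \]
    and the $c_i$ are not all zero. By Lemma~\ref{l:rank}(1), it suffices to show that this component has rank at least $N_1$ after some of the variables are set to zero.

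    \medskip\noindent
    {\bf Case 1: $j\le d$.} Since $df_x$ is surjective, $\partial_ah(x)\ne0$ for some $a$. Keep only the variables $\eta_{a,j,b}$ with this $a$ and this $j$. The component of degree $j$ becomes
    \[
        \partial_ah(x)\sum_{b=1}^{N_1}\eta_{a,j,b}^{\,j},
    \]
    which has rank at least $N_1$.

    \medskip\noindent
    {\bf Case 2: $j>d$.} Let $\delta$ be the largest $d_i$ with $c_i\ne0$, and let $G$ be the component of $h$ of degree $\delta$. Then $\rk G\ge2N_1$. We have $\delta\le d<j\le d\delta$, so $\delta\ge2$, and we can write
    \[
        j=p\delta+q,\qquad 1\le p\le d,\quad 0\le q<\delta,
    \]
    with $p\le d-1$ if $q>0$. For a vector $u$, write $u^{[p]}=(u_1^p,\ldots,u_n^p)$.

    If $q=0$, keep only the variables $u_a=\eta_{a,p,1}$. The component of degree $j$ becomes $G(u^{[p]})$, which has rank at least $N_1$ by Lemma~\ref{l:powers}.

    If $q>0$, keep only the variables $u_a=\eta_{a,p,1}$ and $u'_a=\eta_{a,p+1,1}$. Let $h_{\alpha\beta}(v,v')$ be the part of $h(x+v+v')$ of bidegree $(\alpha,\beta)$; it vanishes unless $\alpha+\beta\le\delta$. The component of degree $j$ becomes
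    \[
        R(u,u')=\sum_{\alpha p+\beta(p+1)=j}h_{\alpha\beta}\big(u^{[p]},{u'}^{[p+1]}\big).
    \]
    Exactly one term has $\alpha+\beta=\delta$, namely
    \[
        R_0=h_{\delta-q,q}\big(u^{[p]},{u'}^{[p+1]}\big).
    \]
    Here $h_{\delta-q,q}(v,v')$ is the coefficient of $t_1^{\delta-q}t_2^q$ in $G(t_1v+t_2v')$. By Lemmas~\ref{l:rank}(3) and~\ref{l:powers}, $\rk R_0\ge N_1$. Finally, consider
    \[
        R_\lambda(u,u')=\lambda^{p(p+1)\delta}\,R(\lambda^{-p-1}u,\lambda^{-p}u').
    \]
    The term indexed by $(\alpha,\beta)$ is multiplied by $\lambda^{p(p+1)(\delta-\alpha-\beta)}$. So $R_\lambda$ is polynomial in $\lambda$, and its value at $\lambda=0$ is $R_0$. For $\lambda\ne0$ it has the same rank as $R$. By Lemma~\ref{l:rank}(2), $\rk R\ge N_1$.
\end{proof}

\appendix
\section{Explicit Bounds}\label{a:bounds}
Take $r=1$, $d\ge3$ and $\rho=2r_1+2$. The constants of Section~\ref{s:dom} are then
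\[
    k=m+2\binom{m+d-1}{d-1},\qquad r_2=\binom{k+d}{d}+\binom{k+d-2}{d-1}^2,
\]
and the proof of Theorem~\ref{t:dom}(2) needs only $\rk f\ge2r_2+2$.

\begin{lemma}\label{l:numbers}
    We have $2r_2+2\le2^{d^22^{d-1}}$.
\end{lemma}
\begin{proof}
    In the notation of Proposition~\ref{p:zero}, let $m_j=|Y_1|+\cdots+|Y_j|$ and $p_j=m_1\cdots m_j$. Then $p_1=1$ and $|M_j|\le p_j$, so
    \[
        m_{j+1}=m_j+|M_j|\le2p_j,\qquad 2p_{j+1}\le(2p_j)^2.
    \]
    Hence $m=m_{d-1}\le2p_{d-2}\le q$, where $q=2^{2^{d-3}}\ge2$. Next,
    \[
        \binom{m+d-1}{d-1}\le1+q+\cdots+q^{d-1}\le2q^{d-1}-1,
    \]
    so $k+1\le5q^{d-1}\le q^{d+2}$. Finally $r_2\le2(k+1)^{2d-2}$, and therefore
    \[
        2r_2+2\le6(k+1)^{2d-2}\le q^{3+(d+2)(2d-2)}\le q^{4d^2}=2^{d^22^{d-1}}.\qedhere
    \]
\end{proof}

\begin{table}[ht]
\centering
\begin{tabular}{c c c c}
\hline\hline
$d$ & $m$ & $k$ & Sufficient rank\\
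\hline
3 & 2 & 14 & 23412\\
4 & 4 & 74 & $10^{10}$\\
5 & 11 & 2741 & $2\cdot10^{25}$\\
6 & 76 & 51243268 & $2\cdot10^{73}$\\
\hline
\end{tabular}
\caption{Ranks beyond which every fiber of a complex polynomial of degree $d$ is dominated by affine space. We have made no attempt to optimize them.}
\end{table}

\section{Historical Background}\label{a:hist}
Three older lines of work meet in this paper. The first is the removal of terms from a polynomial in one variable. Hamilton, and after him Sylvester \cite{Sy}, solved the auxiliary equations of this problem by restricting them to linear spaces, at the price of many new equations of lower degree. The recursion in Proposition~\ref{p:zero} makes the same trade, and it has the same doubly exponential growth.

The second is Brauer's theorem \cite{Br}, which reduces arbitrary forms to diagonal ones by a similar induction. Birch \cite{Bi} and Schmidt \cite{Sc} brought in notions of rank in order to count integer solutions. Kazhdan and Ziegler \cite{KZ} proved that a system of large rank specializes, under a linear substitution, to any given system of the same degrees in a bounded number of variables. The solubility of the equations in Lemmas~\ref{l:hit} and~\ref{l:model} is an instance of their principle. Bik, Draisma and Snowden \cite{BDS} obtained their density theorem by finding subspaces on which the equations can be solved rationally for some of the variables.

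The third is unirationality. Morin \cite{Mo} and Predonzan \cite{Pr} projected from a linear space in order to lower the degree. After \cite{HMP}, Beheshti and Riedl \cite{BR} showed that $n\ge2^{d!}$ suffices for every smooth complex hypersurface, and Cheng \cite{Ch} obtained a smaller, still doubly exponential, bound for the general one. In the affine setting, Hassett and Tschinkel \cite{HT} and Chen and Zhu \cite{CZ1,CZ2} used curves meeting the boundary in a single point to study connectedness by polynomial curves, and to prove density and strong approximation theorems over function fields of curves.

\end{document}
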